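\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\newcommand{\dimv}{\dim_{\rm vis}}
\newcommand{\Esl}{E_{\rm sl}}
\newcommand{\hout}{h_{\rm out}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\Lnc}{\Lambda_{\rm nc}}
\newcommand{\wu}{w^{\rm u}}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Escaping geodesics]{Escaping geodesics of negatively curved\\ manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

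\begin{abstract}
For a complete $n$-manifold of infinite volume, whose curvature is negatively pinched and has bounded derivatives, we show that the geodesic rays from a given point which leave every compact set form a set of directions of Hausdorff dimension $n-1$. This extends a theorem of Fern\'andez and Meli\'an on hyperbolic surfaces to every dimension and to variable curvature. We also show that the nonconical limit set of a finitely generated, geometrically infinite manifold group has dimension at least one. Both results rest on horseshoes placed outside any given compact set, whose entropy also gives the exact dimension of the set of slowly escaping rays.
\end{abstract}

\maketitle

\section{Introduction}

On a noncompact manifold of negative curvature, two classes of geodesic rays stand at opposite extremes: those which remain in a compact set, and those which \emph{escape}, that is, eventually leave every compact set for good. Both classes often have measure zero, and then one asks for their Hausdorff dimension. For bounded rays the answer is the critical exponent, by the theorem of Bishop and Jones \cite{BJ97a}. Escaping rays are much less understood.

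Fern\'andez and Meli\'an \cite{FM01} proved that on every hyperbolic surface of infinite area the escaping directions have full dimension, even when almost every ray is recurrent. Meli\'an, Rodr\'iguez, and Tour\'is \cite{MRT19} obtained a lower bound for the visual dimension on surfaces of pinched curvature. In dimension three, finitely generated groups with injectivity radius bounded below were treated in \cite{BJ97b,Gon08}. Kapovich and Liu showed that a geometrically infinite group has uncountably many nonconical limit points \cite{KL19}. They proved that these form a set of positive dimension for a class of finitely generated Kleinian groups, and of dimension zero for a certain Fuchsian group \cite{KL20}. The closest work to ours is that of Mj and Yang \cite{MY25}. They prove that the nonconical limit set has maximal dimension for infinite regular covers of finite volume manifolds, for hyperbolic surfaces with Cheeger constant zero, and for finitely generated geometrically infinite groups in dimension three. In another direction, Riquelme and Velozo \cite{RV} identified the entropy at infinity with the dimension of the set of recurrent rays which diverge \emph{on average}. All the results on the dimension of escaping rays just listed use low dimension or a group of symmetries. As far as we know, whether the theorem of \cite{FM01} holds in higher dimension has remained open, even for hyperbolic $3$-manifolds.

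Here we answer this question in every dimension and in variable curvature, with no assumption on the topology or the injectivity radius.

Throughout, $M=X/\Gamma$ is a complete connected Riemannian manifold of dimension $n\ge2$ with sectional curvatures $\kappa\le-1$, $X$ is its universal cover, and $G=(g^t)_{t\in\mathbb R}$ is its geodesic flow. We call $M$ \emph{pinched} if $\kappa$ is also bounded below, and \emph{regular} if it is pinched and the derivatives of the curvature are uniformly bounded. Let $U\subset M$ be an open set with nonempty compact boundary, such as a neighborhood of an end or the complement of a point. Define the \emph{depth}
\[
	\rho(x)\eqdef d(x,M\setminus U),
\]
which we also regard as a function on $X$ and on the unit tangent bundles. A ray $\sigma$ \emph{escapes through $U$} if $\rho(\sigma(t))\to\infty$. It does so \emph{slowly} if, moreover, $\rho(\sigma(t))/t\to0$. These properties depend only on the endpoint of a lift of $\sigma$, and hence define subsets $\Esl(U)\subset E(U)$ of $\partial X$. When $U$ is the complement of a point, we omit it from the notation. We write $\dimv$ for the Hausdorff dimension with respect to the visual metrics on $\partial X$ (see Section \ref{sec:geo}).

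\begin{maintheorem}\label{the:1}
Assume that $U$ has infinite volume.
\begin{enumerate}
\item[(i)] If $M$ is regular, then for every $p\in M$ the vectors in $T^1_pM$ whose rays escape through $U$ form a subset of Hausdorff dimension $n-1$ of the round sphere $T^1_pM$.
\item[(ii)] Under the sole assumption $\kappa\le-1$, one has $\dimv E(U)\ge n-1$.
\end{enumerate}
\end{maintheorem}

This gives a dichotomy which applies, in particular, to all negatively curved locally symmetric manifolds.

\begin{corollary}\label{cor:1}
Let $M$ be regular and $p\in M$. The set of escaping directions at $p$ is at most countable if $M$ has finite volume, and has Hausdorff dimension $n-1$ otherwise.
\end{corollary}

Let $\Lambda\subset\partial X$ be the limit set of $\Gamma$ and $\delta_\Gamma$ its critical exponent. The \emph{nonconical limit set} is $\Lnc\eqdef\Lambda\cap E$. It contains $\Esl$, because orbit points at sublinear distance from a ray converge to its endpoint.

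\begin{maintheorem}\label{the:2}
Let $M$ be pinched and geometrically infinite. If $\Gamma$ is finitely generated, or if $\Lambda$ is connected, then $\dimv\Lnc\ge1$.
\end{maintheorem}

By the example in \cite{KL20}, some hypothesis besides geometric infiniteness is needed. The proof also gives the next statement, which Kapovich \cite{Kap09} asked about for real hyperbolic spaces. Liu and Wang \cite{LW23} proved it when $\delta_\Gamma$ is sufficiently small.

\begin{corollary}\label{cor:2}
If $M$ is pinched, $\Gamma$ is finitely generated, and $\delta_\Gamma<1$, then $M$ is geometrically finite.
\end{corollary}

For a last consequence, recall the \emph{entropy at infinity} $\delta_\infty$ of \cite{ST21,CDST}. For a compact set $W\subset X$, let $\Gamma_W$ be the set of $\gamma\in\Gamma$ such that some geodesic segment from $W$ to $\gamma W$ meets $\Gamma W$ only inside $W\cup\gamma W$. Then $\delta_\infty$ is the infimum over $W$ of the critical exponents of the sets $\Gamma_W$.

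\begin{corollary}\label{cor:3}
If $\delta_\infty$ exceeds the critical exponent of the stabilizer of each point of $\partial X$, then $\dimv\Lnc\ge\delta_\infty$. If $M$ is real hyperbolic, has infinite volume, and $\delta_\Gamma=n-1$, then $\dimv\Lnc=n-1$.
\end{corollary}

For real hyperbolic manifolds, the condition $\delta_\Gamma=n-1$ means that the Cheeger constant vanishes. Hence the second assertion extends the two low-dimensional results of \cite{MY25} to all dimensions.

Our strategy comes from the work of Gelfert and Riquelme \cite{GR22} on orbits whose $\omega$-limit set avoids a given set. Following Katok \cite{Kat80}, they select many returning orbit segments and build from them a compact horseshoe of almost full entropy. They then solve the avoidance problem in the symbolic model. For escaping orbits the set to be avoided is all of $T^1M$, so one horseshoe cannot suffice. We need a sequence of them, and we need to know where they lie. The main point is that a horseshoe can be built within a \emph{universal} distance of the segments which generate it. Combined with a concatenation argument, this gives an exact formula. Let
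\[
	\hout(U)\eqdef\lim_{R\to\infty}\sup\big\{\htop(G,K)\colon K\subset T^1M\text{ compact, $G$-invariant, }\rho|_K>R\big\},
\]
where $\sup\emptyset=0$.

\begin{maintheorem}\label{the:3}
One has $\dimv\Esl(U)=\hout(U)$.
\end{maintheorem}

Two further ingredients are borrowed. Extracting a free semigroup from a divergent Poincar\'e series goes back to \cite{BJ97a}. Running for longer and longer times through successive families of arcs is the method of \cite{FM01,MY25}. What is added here is the control on the position of these families and of the arcs which connect them, together with the two counting arguments of Section \ref{sec:proofs}, which produce the families from infinite volume and from finite generation.

Section \ref{sec:geo} collects the geometric tools. Horseshoes are constructed in Section \ref{sec:horse} and concatenated in Section \ref{sec:concat}. The theorems and corollaries are proved in Section \ref{sec:proofs}.

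\section{Geometry and measures at infinity}\label{sec:geo}

\subsection{Gromov products and shadows}
We refer to \cite{GH90,Bou95} for this subsection. The Gromov product $(a|b)_x\eqdef\frac12(d(x,a)+d(x,b)-d(a,b))$ extends continuously to $a,b\in\overline X\eqdef X\cup\partial X$. There is a universal constant $\Delta\ge1$ such that each side of a triangle in $\overline X$ lies within $\Delta$ of the union of the other two, and
\begin{align}
	&(a|c)_x\ge\min\{(a|b)_x,(b|c)_x\}-\Delta,\label{eq:hyp}\\
	&(a|b)_x\le d(x,[a,b])\le(a|b)_x+\Delta.\label{eq:dist}
\end{align}
We often use the identity
\begin{equation}\label{eq:id}
	(a|y)_x+(a|x)_y=d(x,y).
\end{equation}
By convexity, moving the endpoints of a segment by at most $r$ moves the whole segment by at most $r$. If $(a|b)_x\ge t$, then by \eqref{eq:hyp} the points of $[x,a]$ and $[x,b]$ at distance $t$ from $x$ are at most $4\Delta$ apart. The distance between two rays with the same endpoint tends to zero, after a shift of time.

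The \emph{visual metrics} $d_x(\xi,\eta)\eqdef e^{-(\xi|\eta)_x}$ are metrics on $\partial X$ which satisfy $d_x\le e^{d(x,y)}d_y$. Denote by $B_x(\xi,r)$ their closed balls, and by $\xi^x_t$ the point of $[x,\xi)$ at distance $t$ from $x$. Fix $o\in X$ and write $\xi_t\eqdef\xi^o_t$. Let $\lambda_x$ be the Lebesgue measure of $T^1_xX$, carried to $\partial X$. By comparison with the hyperbolic plane, $\sin(\frac12\angle_x)\le d_x$. Hence
\begin{equation}\label{eq:angle}
	\angle_x(\xi,\eta)\le\pi\,d_x(\xi,\eta)
	\quad\text{ and }\quad
	\lambda_x(B_x(\xi,r))\le C_n\,r^{n-1}.
\end{equation}
The \emph{shadow} $\cO_x(y,r)$ is the set of $\xi$ such that $[x,\xi)$ meets the closed ball $B(y,r)$. By \eqref{eq:dist} and \eqref{eq:id}, such a point satisfies $(\xi|y)_x\ge d(x,y)-r$. Therefore
\begin{equation}\label{eq:shadow}
	\diam_{d_x}\cO_x(y,r)\le e^{r+\Delta-d(x,y)},
\end{equation}
and for $t\ge0$
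\begin{equation}\label{eq:ballshadow}
	\cO_x(\xi^x_{t+1+\Delta},1)\subset B_x(\xi,e^{-t})\subset\cO_x(\xi^x_t,4\Delta).
\end{equation}

\subsection{Weights}
The following notion lets us treat visual and spherical dimension together.

\begin{definition}
A \emph{weight} is a $\Gamma$-invariant function $w\colon X\times X\to[0,\infty)$ such that $w(x,z)=w(x,y)+w(y,z)$ for $y\in[x,z]$, and such that for every $r\ge0$
\[
	C_w(r)\eqdef\sup\big\{|w(x,y)-w(x',y')|\colon d(x,x')\le r,\ d(y,y')\le r\big\}<\infty.
\]
\end{definition}

Every weight satisfies
\begin{equation}\label{eq:subadd}
	w(x,z)\le w(x,y)+w(y,z)+2C_w(r)
	\quad\text{ if }\quad d(y,[x,z])\le r.
\end{equation}
For $s>0$, the multiple $sd$ of the distance is a weight.

Assume now that $M$ is regular. For $v\in T^1X$, let $F(v)\ge n-1$ be the trace of the shape operator of the unstable horosphere of $v$. The strong unstable distribution, which is the graph of this operator, is uniformly H\"older continuous \cite[Theorem 7.3]{PPS15}. So $F$ is bounded and uniformly H\"older. For such a function, the integral along a segment changes by a bounded amount when the endpoints move a bounded distance \cite[Lemma 3.2]{PPS15}. Hence
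\[
	\wu(x,y)\eqdef\int_x^yF
\]
is a weight, and so is $\wu-\varepsilon d$ for $\varepsilon\in(0,1)$. We need the following form of the classical volume lemma.

\begin{lemma}\label{lem:volume}
Let $M$ be regular and $r>0$. Up to multiplicative constants depending only on $M$ and $r$,
\[
	\lambda_x(\cO_x(y,r))\asymp e^{-\wu(x,y)}
	\quad\text{ and }\quad
	\lambda_x(B_x(\xi,e^{-t}))\asymp e^{-\wu(x,\xi^x_t)}\quad(t\ge0).
\]
Moreover, all the measures $\lambda_x$ have the same null sets.
\end{lemma}

\begin{proof}
Write the volume in polar coordinates at $x$ as $J\,dt\,d\lambda_x$. Along a ray from $x$, let $S_1$ be the shape operator of the spheres about $x$, and $S_2$ that of the unstable horospheres. Then $\partial_t\log J=\operatorname{tr}S_1$. Both operators are at least the identity and solve the same Riccati equation. So $V=S_1-S_2$ satisfies $V'=-S_1V-VS_2$, and $\|V(t)\|\le Ce^{-2t}$ for $t\ge1$. It follows that $J(z)\asymp e^{\wu(x,z)}$ if $d(x,z)\ge1$, while $J$ is bounded on $B(x,1)$.

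A ray towards $\cO_x(y,r)$ spends time at most $2r$ in $B(y,r)$, and time at least $1$ in the part of $B(y,r+2)$ where $d(x,\cdot)\ge1$. By pinching, the volumes of these two balls are bounded above and below. This gives the first estimate, and the second follows from \eqref{eq:ballshadow}.

Given $x,x'\in X$, we deduce that $\lambda_{x'}(B_x(\xi,5\theta))\le C\lambda_x(B_x(\xi,\theta))$ for all $\xi$ and all small $\theta$. By the Vitali covering lemma, $\lambda_{x'}\le C\lambda_x$ on open sets, and hence on Borel sets.
\end{proof}

\subsection{Broken geodesics}
A \emph{chain} is a finite or infinite sequence $(z_i)$ in $X$, together with numbers $a_i\ge0$, such that
\[
	(z_{i-1}|z_{i+1})_{z_i}\le a_i
	\quad\text{ and }\quad
	d(z_i,z_{i+1})\ge a_i+a_{i+1}+10\Delta .
\]
The next lemma is a version of the local-to-global principle. It is essential for us that the constant in item (iii) does not depend on the numbers $a_i$.

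\begin{lemma}\label{lem:chain}
Every chain has the following properties.
\begin{enumerate}
\item[(i)] If $j<i$, then $(z_j|z_{i-1})_{z_i}\ge a_i+9\Delta$. If $j<i<k$, then $(z_j|z_k)_{z_i}\le a_i+2\Delta$.
\item[(ii)] The numbers $t_i\eqdef d(z_0,z_i)-a_i$ satisfy $t_1\ge8\Delta$ and $t_{i+1}\ge t_i+8\Delta$ for $i\ge1$. Each infinite end of the chain converges to a point of $\partial X$.
\item[(iii)] The geodesic joining the two ends of the chain lies within $3\Delta$ of $\bigcup_i[z_i,z_{i+1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction on $i>j$ that
\begin{equation}\label{eq:ind}
	(z_j|z_{i-1})_{z_i}\ge a_i+9\Delta
	\quad\text{ and }\quad
	(z_j|z_{i+1})_{z_i}\le a_i+\Delta.
\end{equation}
The first inequality is clear for $i=j+1$. Otherwise it follows from \eqref{eq:id} and the second inequality for $i-1$. It implies the second one for $i$, since by \eqref{eq:hyp} the smaller of the two products is at most $a_i+\Delta$. Reversing the chain, we get $(z_k|z_{i+1})_{z_i}\ge a_i+9\Delta$ for $k>i$. One more use of \eqref{eq:hyp} proves (i).

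By \eqref{eq:ind}, $d(z_0,z_{i+1})\ge d(z_0,z_i)+d(z_i,z_{i+1})-2a_i-2\Delta$, which gives the growth of $t_i$. For $k>i$, item (i) and \eqref{eq:id} give $(z_i|z_k)_{z_0}\ge t_i-2\Delta$. This proves (ii).

It suffices to prove (iii) for a finite chain $z_j,\ldots,z_k$. Let $m_i\in[z_i,z_{i+1}]$ be at distance $a_i+5\Delta$ from $z_i$. Then
\[
	d(m_i,[z_j,z_i])\ge d(z_i,m_i)-(z_j|m_i)_{z_i}
	\ge a_i+5\Delta-(z_j|z_{i+1})_{z_i}\ge4\Delta,
\]
and likewise $d(m_i,[z_{i+1},z_k])\ge4\Delta$. As quadrilaterals are $2\Delta$-thin, $m_i$ is within $2\Delta$ of a point $m_i'\in[z_j,z_k]$. The segment $[m'_i,m'_{i+1}]$ lies within $2\Delta$ of $[m_i,m_{i+1}]$, and hence within $3\Delta$ of $[m_i,z_{i+1}]\cup[z_{i+1},m_{i+1}]$. The segments $[z_j,m'_j]$ and $[m'_{k-1},z_k]$ lie within $2\Delta$ of the chain. Together these segments cover $[z_j,z_k]$.
\end{proof}

\subsection{Elementary sets}
Let $\Gamma_\zeta$ be the stabilizer of $\zeta\in\partial X$. We call $A\subset\Gamma$ \emph{elementary} if it is contained in a coset $\Gamma_\zeta g$. In this case $A^{-1}$ is elementary too.

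\begin{lemma}\label{lem:elem}
Let $A$ be infinite and elementary, and let $y,y'\in X$. There are $c>0$ and a set $Z\subset\partial X$ of at most two points, each fixed by a nontrivial element of $\Gamma$, such that
\[
	\max_{\zeta\in Z}\,(\gamma y'|\zeta)_y\ge\tfrac12d(y,\gamma y')-c
	\quad\text{ for every }\gamma\in A.
\]
In particular, $Ay'$ accumulates only on $Z$.
\end{lemma}

\begin{proof}
Let $A\subset\Gamma_\zeta g$. If $\Gamma_\zeta$ contains a loxodromic element, then by discreteness it preserves the axis of that element. So $Ay'$ stays at bounded distance from the axis, and we take for $Z$ its endpoints. Otherwise $\Gamma_\zeta$ is parabolic, and $Ay'$ lies on a single horosphere centered at $\zeta$. Then $2(\gamma y'|\zeta)_y-d(y,\gamma y')$ does not depend on $\gamma\in A$, and we take $Z=\{\zeta\}$.
\end{proof}

\subsection{Entropy and dimension}
We include the short proof of a well-known fact.

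\begin{lemma}\label{lem:entdim}
Let $K\subset T^1M$ be nonempty, compact, and $G$-invariant. Let $K^+\subset\partial X$ be the set of forward endpoints of the lifts of its vectors. Then $\dimv K^+=\htop(G,K)$.
\end{lemma}

\begin{proof}
By \cite{Bow73}, $\htop(G,K)$ is the limit as $\varepsilon\to0$ of the critical value of $s$ for the sums $\sum_ie^{-st_i}$, taken over countable covers of $K$ by $(t_i,\varepsilon)$-dynamical balls with all $t_i$ large. Let $K_0\subset T^1X$ be a compact set projecting onto $K$. Its endpoints form a set of the same dimension as $K^+$.

For $\varepsilon$ small, the vectors of $K_0$ above a $(t,\varepsilon)$-dynamical ball have their endpoints in a bounded number of shadows, each of diameter at most $Ce^{-t}$ by \eqref{eq:shadow}. Conversely, consider the vectors of $K_0$ with endpoints in a ball $B_o(\xi,e^{-t})$. Their foot points at times $0$ and $t$ lie in two balls of bounded radius, which project into a fixed compact subset of $M$. Cut these balls into small pieces. By convexity, the vectors are then covered by a number of $(t,\varepsilon)$-dynamical balls which is bounded independently of $t$ and $\xi$. So the two kinds of covers give the same critical value.
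\end{proof}

\section{Approximating families of arcs by horseshoes}\label{sec:horse}

\subsection{Coding}
A \emph{scheme} consists of points $y_i\in X$ and numbers $a_i\ge0$ for $i\ge0$, and of finite nonempty sets $L_i\subset\Gamma$ for $i\ge1$. We require that for all $h\in L_i$, $\bar h\in L_i\setminus\{h\}$, and $h'\in L_{i+1}$,
\begin{align}
	(h^{-1}y_{i-1}|h'y_{i+1})_{y_i}&\le a_i,\label{eq:A1}\\
	d(y_{i-1},hy_i)&\ge a_{i-1}+a_i+10\Delta,\label{eq:A2}\\
	(y_{i-1}|\bar hy_i)_{hy_i}&\ge a_i+10\Delta.\label{eq:A3}
\end{align}
A word $\omega=(h_i)\in\prod_iL_i$ defines the chain $z_i\eqdef h_1\cdots h_iy_i$, which starts at $z_0=y_0$. Let $\xi(\omega)$ be its limit and let $t_i$ be as in Lemma \ref{lem:chain}. Then
\begin{equation}\label{eq:near}
	(z_i|\xi(\omega))_{z_0}\ge t_i-2\Delta,
\end{equation}
so the map $\omega\mapsto\xi(\omega)$ is continuous.

\begin{lemma}\label{lem:code}
Consider a word $\omega$, its limit $\xi=\xi(\omega)$, an index $i\ge1$, and $t\in[t_i,t_{i+1}]$.
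\begin{enumerate}
\item[(i)] If $\xi(\omega')\in B_{z_0}(\xi,e^{-t})$, then $\omega$ and $\omega'$ have the same first $i$ letters.
\item[(ii)] One has $d(\xi^{z_0}_t,z_i)\le3d(z_i,z_{i+1})$.
\item[(iii)] Let $w$ be a weight. Let $P_l$ be probability vectors on $L_l$ and $e_l\ge0$ numbers such that
\[
	\log P_l(h)\le e_l-w(y_{l-1},hy_l)-2C_w(a_{l-1}+3\Delta)\quad\text{ for all }h\in L_l.
\]
Then the image $\nu$ of $\bigotimes_lP_l$ in $\partial X$ satisfies
\[
	\log\nu\big(B_{z_0}(\xi,e^{-t})\big)\le-w(z_0,\xi^{z_0}_t)+\sum_{l\le i}e_l+C_w\big(3d(z_i,z_{i+1})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\omega$ and $\omega'$ first differ at the index $l$, and mark with primes the objects defined by $\omega'$. Lemma \ref{lem:chain} (i), \eqref{eq:A3}, and \eqref{eq:hyp} give $(z_0|z'_l)_{z_l}\ge a_l+8\Delta$. The same holds with $z_l$ and $z'_l$ exchanged. By \eqref{eq:id},
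\[
	(z_l|z'_l)_{z_0}\le\min\{t_l,t'_l\}-8\Delta.
\]
By \eqref{eq:hyp}, one of the three products $(z_l|\xi)_{z_0}$, $(\xi|\xi')_{z_0}$, $(\xi'|z'_l)_{z_0}$ is at most $\min\{t_l,t'_l\}-6\Delta$. By \eqref{eq:near}, it is the second one. So $(\xi|\xi')_{z_0}<t_l$, and (i) follows because $(t_l)$ is increasing.

The point $z_i$ is within $a_i+3\Delta$ of $[z_0,\xi)$, and $|t-d(z_0,z_i)|\le d(z_i,z_{i+1})$. Hence $d(\xi^{z_0}_t,z_i)\le2a_i+6\Delta+d(z_i,z_{i+1})$, which gives (ii).

Finally, $z_{l-1}$ is within $a_{l-1}+3\Delta$ of $[z_0,z_l]$. Applying \eqref{eq:subadd} repeatedly, we get
\[
	\sum_{l\le i}\log P_l(h_l)\le\sum_{l\le i}e_l-w(z_0,z_i).
\]
Together with (i) and (ii), this proves (iii).
\end{proof}

\subsection{Schottky families}
By the \emph{depth} of a segment we mean the minimum of $\rho$ on it.

\begin{definition}
A \emph{Schottky family} is a triple $(x,S,a)$, where $x\in X$, $a\ge0$, and $S\subset\Gamma$ is finite with $\card S\ge2$, such that for all $\gamma,\gamma'\in S$ and $\bar\gamma\in S\setminus\{\gamma\}$
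\[
	(\gamma^{-1}x|\gamma'x)_x\le a,\qquad
	d(x,\gamma x)\ge2a+20\Delta,\qquad
	(x|\bar\gamma x)_{\gamma x}\ge a+20\Delta.
\]
Its \emph{depth} is the least depth of the segments $[x,\gamma x]$, $\gamma\in S$. Given a weight $w$, the family is \emph{$w$-large} if
\[
	\sum_{\gamma\in S}e^{-w(x,\gamma x)}\ge e^{2C_w(a+6\Delta)}.
\]
The weight $w$ is \emph{abundant} if there are $w$-large Schottky families of arbitrarily large depth.
\end{definition}

A Schottky family defines the constant scheme $y_i=x$, $L_i=S$, with $a_i=a$ or with $a_i=a+3\Delta$. If the family is $w$-large, the probability vector proportional to $e^{-w(x,\gamma x)}$ satisfies the hypothesis of Lemma \ref{lem:code} (iii) with $e_l=0$.

\begin{lemma}\label{lem:horseshoe}
Let $s>0$. If there is an $sd$-large Schottky family of depth at least $R$, then there is a compact $G$-invariant set $K$ with $\rho|_K\ge R-3\Delta$ and $\htop(G,K)\ge s$.
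\end{lemma}

\begin{proof}
Each element of $S^{\mathbb Z}$ defines a bi-infinite chain, and hence a geodesic. Let $K$ be the closure of the set of vectors tangent to the projections of these geodesics. By Lemma \ref{lem:chain} (iii), $K$ is compact and $\rho|_K\ge R-3\Delta$. The measure $\nu$ of the constant scheme is carried by a compact subset of $K^+$. By Lemma \ref{lem:code} (iii), it gives mass at most $Cr^s$ to balls of radius $r$ centered on this subset. The mass distribution principle and Lemma \ref{lem:entdim} conclude the proof.
\end{proof}

\subsection{Building a horseshoe near given arcs}
For $y,y'\in X$ let
\[
	A_R(y,y')\eqdef\{\gamma\in\Gamma\colon[y,\gamma y']\text{ has depth at least }R\}.
\]

\begin{proposition}\label{pro:horse}
Let $w$ be a weight. Assume that $A=A_R(y,y')$ is not elementary and that for some $\varepsilon>0$
\[
	\sum_{\gamma\in A}e^{-w(y,\gamma y')-\varepsilon d(y,\gamma y')}=\infty.
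\]
Then there is a $w$-large Schottky family of depth at least $R-2\Delta$.
\end{proposition}

\begin{proof}
We first close up the arcs. Fix $g_0\in A$, and let $x\eqdef y$ and $A_0\eqdef Ag_0^{-1}$. This set contains the identity and lies in no stabilizer $\Gamma_\zeta$. For $\gamma\in A$, the segment $[x,\gamma g_0^{-1}x]$ lies within $\Delta$ of $[y,\gamma y']\cup\gamma g_0^{-1}[g_0y',y]$. So $A_0\subset A_{R-\Delta}(x,x)$. The numbers $q(\gamma)\eqdef e^{-w(x,\gamma x)-\varepsilon d(x,\gamma x)}$ have infinite sum over $A_0$.

Next we select initial and final directions. Put the mass $q(\gamma)$ at the point $(\gamma x,\gamma^{-1}x)$, for $\gamma\in A_0$. As $\overline X\times\overline X$ is compact, there is a point $(\xi^+,\xi^-)$ all of whose neighborhoods have infinite mass. By discreteness, $\xi^\pm\in\partial X$. There is $g\in A_0$ with $g^{-1}\xi^-\ne\xi^+$: take the identity if $\xi^-\ne\xi^+$, and otherwise any element which does not fix $\xi^+$. Let $A_1$ be the set of products $\gamma g$ with $\gamma\in A_0$ and $(\gamma x,\gamma^{-1}x)$ in a small neighborhood of $(\xi^+,\xi^-)$. The point $(\gamma g)^{-1}x$ is then close to $g^{-1}\xi^-$, and $\gamma gx$ is at distance $d(x,gx)$ from a point close to $\xi^+$. So there is $a\ge0$ such that
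\[
	(\gamma^{-1}x|\gamma'x)_x\le a\quad\text{ for all }\gamma,\gamma'\in A_1.
\]
Moreover, $q$ has infinite sum over $A_1$. Since $g$ was chosen in $A_0$, thinness of triangles gives $A_1\subset A_{R-2\Delta}(x,x)$.

Finally we select a return time. For $T\in\mathbb N$, let $\sigma_T$ be the sum of $e^{-w(x,\gamma x)}$ over those $\gamma\in A_1$ with $T\le d(x,\gamma x)<T+1$. As $\sum_Te^{-\varepsilon T}\sigma_T=\infty$, we have $\limsup_T\sigma_T=\infty$. Let $r\eqdef2a+40\Delta+1$ and $N\eqdef\card(\Gamma x\cap B(x,r))$. The elements counted in $\sigma_T$ can be split into $N$ classes, in each of which the points $\gamma x$ are more than $r$ apart. Some class $S$ contributes at least $\sigma_T/N$. For distinct $\gamma,\bar\gamma\in S$,
\[
	(x|\bar\gamma x)_{\gamma x}\ge\tfrac12(r-1)=a+20\Delta.
\]
Choose $T\ge2a+20\Delta$ with $\sigma_T/N\ge2e^{2C_w(a+6\Delta)}$. As $w\ge0$, this forces $\card S\ge2$. Then $(x,S,a)$ is the required family.
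\end{proof}

\section{Concatenating horseshoes}\label{sec:concat}

\begin{proposition}\label{pro:concat}
Let $w$ be an abundant weight. There are a compact set $Z\subset\Esl(U)$ and a probability measure $\nu$ on $Z$ with the following property. For every $\eta>0$ there is $C>0$ such that
\begin{equation}\label{eq:frostman}
	\nu\big(B_o(\xi,e^{-t})\big)\le Ce^{-w(o,\xi_t)+\eta t}
	\quad\text{ for all }\xi\in Z,\ t\ge0.
\end{equation}
In particular, if $sd$ is abundant, then $\dimv\Esl(U)\ge s$.
\end{proposition}

\begin{proof}
Let $(x_j,S_j,b_j)$, $j\ge1$, be $w$-large Schottky families whose depths tend to infinity. We are free to conjugate each of them by an element of $\Gamma$ and to pass to a subsequence.

\begin{claim}\label{cla:radial}
We may assume that the depth of $[x_j,x_{j+1}]$ tends to infinity.
\end{claim}

\begin{proof}
Let $o_j\in X$ be a point nearest to $x_j$ with $\rho(o_j)=0$. As $\partial U$ is compact, after conjugating we have $d(o,o_j)\le c$ for some constant $c$. On $[o_j,x_j]$ the depth equals the distance to $o_j$. So $\rho\ge d(o,\cdot)-3c$ on $[o,x_j]$. By thinness of triangles,
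\[
	\rho\ge d(o,\cdot)-3c-2\Delta\quad\text{ on }[x_j,x_{j+1}].
\]
Pass to a subsequence for which $x_j$ converges to a point of $\partial X$. Then $d(o,[x_j,x_{j+1}])\ge(x_j|x_{j+1})_o\to\infty$.
\end{proof}

\begin{claim}\label{cla:bridge}
There are elements $c_j\in\Gamma$ such that the depth of $[x_j,c_jx_{j+1}]$ tends to infinity, $d(x_j,c_jx_{j+1})\ge b_j+b_{j+1}+16\Delta$, and for all $\gamma\in S_j$ and $\gamma'\in S_{j+1}$
\[
	(\gamma^{-1}x_j|c_jx_{j+1})_{x_j}\le b_j+3\Delta,
	\qquad
	(c_j^{-1}x_j|\gamma'x_{j+1})_{x_{j+1}}\le b_{j+1}+3\Delta.
\]
\end{claim}

\begin{proof}
For $\alpha\in S_j$, let $\alpha^\pm$ be the limits of the chain $(\alpha^mx_j)_{m\in\mathbb Z}$. Define $\beta^\pm$ for $\beta\in S_{j+1}$ likewise. By Lemma \ref{lem:code} (i), distinct $\beta$ have distinct $\beta^+$. So we can choose $\alpha$ and $\beta$ with $\alpha^-\ne\beta^+$. By \eqref{eq:id}, as $m\to\infty$,
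\[
	(\alpha^m\beta^mx_{j+1}|\alpha^mx_j)_{x_j}
	=d(x_j,\alpha^mx_j)-(\beta^mx_{j+1}|\alpha^{-m}x_j)_{x_j}\to\infty.
\]
Hence $\alpha^m\beta^mx_{j+1}\to\alpha^+$. Symmetrically, $(\alpha^m\beta^m)^{-1}x_j\to\beta^-$. By Lemma \ref{lem:chain} (i),
\[
	(\gamma^{-1}x_j|\alpha^+)_{x_j}\le b_j+2\Delta
	\quad\text{ and }\quad
	(\beta^-|\gamma'x_{j+1})_{x_{j+1}}\le b_{j+1}+2\Delta.
\]
So $c_j\eqdef\alpha^m\beta^m$ satisfies the three inequalities when $m$ is large.

The segment $[x_j,c_jx_{j+1}]$ is a translate of $[\alpha^{-m}x_j,\beta^mx_{j+1}]$, which lies within $2\Delta$ of
\[
	[\alpha^{-m}x_j,x_j]\cup[x_j,x_{j+1}]\cup[x_{j+1},\beta^mx_{j+1}].
\]
By Lemma \ref{lem:chain} (iii) and Claim \ref{cla:radial}, the depths of these three segments tend to infinity with $j$, uniformly in $m$.
\end{proof}

Let $N_j\ge1$ be integers, to be fixed below, and take for $(L_i)$ the sequence
\[
	\underbrace{S_1,\ldots,S_1}_{N_1},\ \{c_1\},\ \underbrace{S_2,\ldots,S_2}_{N_2},\ \{c_2\},\ \ldots
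\]
Say that the index $i\ge0$ has \emph{stage} $j$ if exactly $j-1$ of the sets $L_1,\ldots,L_i$ are singletons. In this case let $y_i\eqdef x_j$ and $a_i\eqdef b_j+3\Delta$. By Claim \ref{cla:bridge}, this is a scheme. Let $Z$ be the set of limits of its words. Equip $S_j$ with the probability vector proportional to $e^{-w(x_j,\gamma x_j)}$, and let $\nu$ be the resulting measure on $Z$. Lemma \ref{lem:code} (iii) applies with $e_l=0$ when $L_l=S_j$, and with $e_l=w(x_j,c_jx_{j+1})+2C_w(b_j+6\Delta)$ when $L_l=\{c_j\}$.

Let $\xi\in Z$, with chain $(z_i)$. The depth of $[z_i,z_{i+1}]$ tends to infinity. By Lemma \ref{lem:chain} (iii), so does the infimum of $\rho$ on the ray $[z_i,\xi)$. Hence $\xi\in E(U)$.

By Lemma \ref{lem:code} (ii) and (iii), there are constants $D_j$, independent of $\xi$ and of all the integers $N_k$, such that
\[
	\rho(\xi^{x_1}_t)\le D_j
	\quad\text{ and }\quad
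	\log\nu\big(B_{x_1}(\xi,e^{-t})\big)\le-w(x_1,\xi^{x_1}_t)+D_j
\]
whenever $t\in[t_i,t_{i+1}]$ and $i\ge1$ has stage $j$. Now choose $N_{j-1}\ge jD_j$ for every $j\ge2$. For $i$ of stage $j\ge2$ we have $t\ge t_i\ge i\ge N_{j-1}$, so that $D_j\le t/j$. Thus $\xi\in\Esl(U)$, and \eqref{eq:frostman} holds with $x_1$ in place of $o$. Changing the base point only changes $C$. The last assertion is the mass distribution principle.
\end{proof}

\section{Proofs of Theorems \ref{the:1}--\ref{the:3} and Corollaries \ref{cor:1}--\ref{cor:3}}\label{sec:proofs}

For $0<R\le R'$, the subset $\{R\le\rho\le R'\}$ of $M$ is compact. So there is a finite set $Y_R\subset X$ such that every point of $X$ of depth $R$ is within distance $1$ of $\Gamma Y_R$. When $y$ and $y'$ are fixed, we abbreviate $|\gamma|\eqdef d(y,\gamma y')$.

\subsection{Slowly escaping rays}

\begin{proof}[Proof of Theorem \ref{the:3}]
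Let
\[
	Z_R\eqdef\Big\{\xi\in\partial X\colon\liminf_{t\to\infty}\rho(\xi_t)>R,\ \liminf_{t\to\infty}\frac{\rho(\xi_t)}t=0\Big\},
	\qquad s_\infty\eqdef\lim_{R\to\infty}\dimv Z_R.
\]
We prove that
\begin{equation}\label{eq:three}
	\dimv\Esl(U)=s_\infty=\hout(U).
\end{equation}
The set $Z_R$ contains $\Esl(U)$. It also contains $K^+$ for every compact invariant $K$ with $\rho|_K>R$. By Lemma \ref{lem:entdim}, both outer terms of \eqref{eq:three} are therefore at most $s_\infty$. In view of Lemma \ref{lem:horseshoe} and Proposition \ref{pro:concat}, it remains to show that $sd$ is abundant whenever $0<s<s_\infty$.

Fix $s'\in(s,s_\infty)$, $R>0$, and a countable dense subset of $X$. Given $\xi\in Z_R$, choose $T$ such that $\rho(\xi_t)>R$ for all $t\ge T$. Choose $y$ in the dense subset with $d(y,\xi_T)\le1$. For $t\ge T$, follow a shortest path from $\xi_t$ to $\{\rho=0\}$ until the depth equals $R$. It stops within distance $1$ of a point $\gamma y'$ with $y'\in Y_R$. Then
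\[
	\gamma\in A_{R-\Delta-1}(y,y')
	\quad\text{ and }\quad
	d(\xi_t,\gamma y')\le\rho(\xi_t)+1.
\]
Let $t\to\infty$ along a sequence with $\rho(\xi_t)/t\to0$. We find one $y'\in Y_R$ and elements $\gamma_k\in A_{R-\Delta-1}(y,y')$ such that
\begin{equation}\label{eq:approx}
	|\gamma_k|\to\infty
	\quad\text{ and }\quad
	(\xi|\gamma_ky')_y/|\gamma_k|\to1.
\end{equation}

There are countably many pairs $(y,y')$. So for one of them the set $Z'$ of points $\xi$ admitting such a sequence has dimension greater than $s'$. Let $A\eqdef A_{R-\Delta-1}(y,y')$. As $Ay'$ accumulates on the infinite set $Z'$, Lemma \ref{lem:elem} shows that $A$ is not elementary. Choose $\theta<1$ with $\theta s'>s$. By \eqref{eq:approx}, each point of $Z'$ belongs to infinitely many of the sets $\{\xi\colon(\xi|\gamma y')_y\ge\theta|\gamma|\}$, $\gamma\in A$. Their $d_y$-diameters are at most $e^{\Delta-\theta|\gamma|}$. Since $\dimv Z'>s'$, this forces $\sum_{\gamma\in A}e^{-\theta s'|\gamma|}=\infty$. Proposition \ref{pro:horse} gives an $sd$-large family of depth at least $R-3\Delta-1$. As $R$ was arbitrary, $sd$ is abundant.
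\end{proof}

\subsection{Infinite volume}

\begin{proof}[Proof of Theorem \ref{the:1}]
Take for $o$ a lift of $p$, and let $m$ be the Liouville measure. Suppose first that the vectors escaping through $U$ form a set of positive measure. Then $\lambda_x(E(U))>0$ for some $x$. Item (ii) follows from \eqref{eq:angle}, and item (i) from the last assertion of Lemma \ref{lem:volume}.

Assume from now on that this set has measure zero. Let $w\eqdef\wu$ in case (i) and $w\eqdef(n-1)d$ in case (ii). We show that $w-\varepsilon d$ is abundant for every $\varepsilon\in(0,1)$. Fix $R>0$. Given $y,y'\in X$, let $V(\gamma)\subset T^1X$ be the set of vectors with foot point in $B(y,1)$ whose ray meets $B(\gamma y',1)$.

\begin{claim}\label{cla:kac}
There are $y,y'\in X$ such that $A\eqdef A_{R-1}(y,y')$ satisfies
\begin{equation}\label{eq:kac}
	\sum_{\gamma\in A}(1+|\gamma|)\,m(V(\gamma))=\infty.
\end{equation}
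\end{claim}

\begin{proof}
Suppose first that the vectors whose entire forward orbit stays in $\{\rho>R\}$ have positive measure. Almost none of them escapes through $U$, so almost all of their rays have an accumulation point in $M$. Choosing $y,y'$ in a countable dense set, we find a pair for which a set of vectors of positive measure belongs to $V(\gamma)$ for infinitely many $\gamma\in A_{R-1}(y,y')$. The Borel--Cantelli lemma gives \eqref{eq:kac}.

In the remaining case we argue as in Kac's lemma. Almost every vector $v\in T^1M$ with $\rho(v)>R$ reaches depth $R$ at a first time $\tau(v)\in(0,\infty)$. As $m$ is invariant under the flip, it also reaches depth $R$ in the past. Let $W\eqdef\{v\in T^1M\colon R<\rho(v)\le R+1\}$. Then almost every vector of depth greater than $R$ has the form $g^k(v)$, with $v\in W$ and an integer $0\le k<\tau(v)$. Since $U$ has infinite volume and $m$ is $G$-invariant,
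\[
	\infty=m(\{\rho>R\})\le\sum_{k\ge0}m(\{v\in W\colon\tau(v)>k\})\le\int_W(1+\tau)\,dm.
\]
The foot points of $W$ are covered by the projections of finitely many balls $B(y,1)$. Lift $v\in W$ to one of them. At time $\tau(v)$ the lifted ray is within distance $1$ of some $\gamma y'$ with $y'\in Y_R$. Then the lift belongs to $V(\gamma)$, we have $\gamma\in A_{R-1}(y,y')$, and $\tau(v)\le|\gamma|+2$. So \eqref{eq:kac} holds for one of these finitely many pairs $(y,y')$.
\end{proof}

\begin{claim}\label{cla:nonelem}
A set $A$ satisfying \eqref{eq:kac} is not elementary.
\end{claim}

\begin{proof}
Suppose that it is, and let $Z$ be given by Lemma \ref{lem:elem}. Consider the sets $V(\gamma)$ with $\gamma\in A$ and $T\le|\gamma|<T+1$. A vector lies in at most $\card(\Gamma y'\cap B(y',10))$ of them. If a vector with foot point $x$ and endpoint $\xi$ lies in one of them, then $(\xi|\gamma y')_x\ge T-2$. By \eqref{eq:hyp}, we get $(\xi|\zeta)_x\ge T/2-c'$ for some $\zeta\in Z$ and a constant $c'$. By \eqref{eq:angle}, the measures of these sets add up to at most $Ce^{-(n-1)T/2}$. This contradicts \eqref{eq:kac}.
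\end{proof}

We have $m(V(\gamma))\le Ce^{-w(y,\gamma y')}$, by Lemma \ref{lem:volume} in case (i), and by \eqref{eq:angle} and \eqref{eq:shadow} in case (ii). So \eqref{eq:kac} implies
\[
	\sum_{\gamma\in A}e^{-w(y,\gamma y')+\varepsilon|\gamma|/2}=\infty.
\]
By Claim \ref{cla:nonelem} and Proposition \ref{pro:horse}, there is a $(w-\varepsilon d)$-large family of depth at least $R-1-2\Delta$. Thus $w-\varepsilon d$ is abundant. In case (ii), Proposition \ref{pro:concat} gives $\dimv\Esl(U)\ge n-1-\varepsilon$, as required.

In case (i), let $Z$ and $\nu$ be given by Proposition \ref{pro:concat} for $\wu-\varepsilon d$. By \eqref{eq:frostman} with $\eta=\varepsilon$ and Lemma \ref{lem:volume},
\[
	\nu(B_o(\xi,r))\le Cr^{-2\varepsilon}\lambda_o(B_o(\xi,r/3))
	\quad\text{ for all }\xi\in Z,\ r\in(0,1].
\]
Let $D$ be a ball of radius $r$ for the angular metric $\angle_o$. Choose a maximal subset $\{\xi^{(k)}\}$ of $D\cap Z$ which is $r$-separated for $d_o$. The balls $B_o(\xi^{(k)},r)$ cover $D\cap Z$. The balls $B_o(\xi^{(k)},r/3)$ are disjoint, and by \eqref{eq:angle} they lie in an angular ball of radius $(1+\pi)r$. Hence
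\[
	\nu(D)\le Cr^{-2\varepsilon}\sum_k\lambda_o\big(B_o(\xi^{(k)},r/3)\big)\le C'r^{\,n-1-2\varepsilon}.
\]
So $Z\subset E(U)$ has dimension at least $n-1-2\varepsilon$ for the angular metric. Letting $\varepsilon\to0$ proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
If the volume is finite, every point of $\partial X$ is a conical limit point or a parabolic fixed point \cite{Bow95}, and there are at most countably many of the latter. Otherwise apply Theorem \ref{the:1} (i) to $U=M\setminus\{p\}$.
\end{proof}

\subsection{Nonconical limit sets}
In this subsection $U$ is the complement of the projection of $o$, so that $\rho=d(\cdot,\Gamma o)$.

\begin{proof}[Proof of Theorem \ref{the:2}]
We use two facts from \cite{Bow95}. A pinched manifold is geometrically finite if and only if the thick part of its convex core is compact. The convex hull of $\Lambda$ lies within a bounded distance of the union of the geodesics with both endpoints in $\Lambda$. They provide constants $\varepsilon_0,\theta>0$ and points $x_j\in X$ such that
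\[
	\rho(x_j)\to\infty,\qquad
	\diam_{d_{x_j}}\Lambda>3\theta,\qquad
	d(x_j,\gamma x_j)\ge\varepsilon_0\ \text{ for all }\gamma\ne\mathrm{id}.
\]
By volume comparison, for every $r>0$ there is $N(r)$ such that
\begin{equation}\label{eq:pack}
	\card(\Gamma x_j\cap B(z,r))\le N(r)\quad\text{ for all $j$ and all }z\in X.
\end{equation}
In the case where $\Lambda$ is connected and $\Gamma$ is not finitely generated, we argue by contradiction and assume $\dimv\Lnc<1$. We will show in both cases that $sd$ is abundant for every $s\in(0,1)$. By Proposition \ref{pro:concat}, this proves the theorem.

\begin{claim}\label{cla:continuum}
For every large $R$ and all large $j$ there is a connected set $\Sigma\subset\partial X$ of $d_{x_j}$-diameter greater than $3\theta$ with the following property. For all $\xi\in\Sigma$ outside a set of one-dimensional Hausdorff measure zero, the ray $[x_j,\xi)$ reaches depth $R$.
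\end{claim}

\begin{proof}
Suppose that $\Gamma$ is generated by $\gamma_1,\ldots,\gamma_k$, and let $\rho(x_j)>R>\max_id(o,\gamma_io)$. The union of the translates of the segments $[o,\gamma_io]$ is connected, lies in $\{\rho<R\}$, and accumulates on all of $\Lambda$. Take for $\Sigma$ its radial projection from $x_j$ to $\partial X$.

In the other case take $\Sigma=\Lambda$. By our assumption and \eqref{eq:three}, $\dimv Z_{R-1}<1$ for large $R$. If $\rho(x_j)>R$ and the ray from $x_j$ to $\xi\in\Lambda$ never reaches depth $R$, then $\xi\in\Lnc\cup Z_{R-1}$. This set has dimension less than $1$.
\end{proof}

Fix such an $R$, and write $A(y,y')\eqdef A_{R-1-\Delta}(y,y')$ for $y,y'\in Y_R$. Let $D\eqdef\log(1/\theta)+3\Delta$. Let $A^j(y,y')$ be the set of those $\gamma\in A(y,y')$ for which $[y,\gamma y']$ passes within $D$ of $\Gamma x_j$. As $\rho(x_j)\to\infty$, each $\gamma$ belongs to $A^j(y,y')$ for only finitely many $j$.

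\begin{claim}\label{cla:pairs}
There is $c>0$ such that for all large $j$
\[
	\sum_{y,y'\in Y_R}\ \sum_{\gamma\in A^j(y,y')}(1+|\gamma|)\,e^{-|\gamma|}\ge c.
\]
\end{claim}

\begin{proof}
Choose $\eta,\eta'\in\Sigma$ with $d_{x_j}(\eta,\eta')>3\theta$, and let $I\eqdef\Sigma\cap B_{x_j}(\eta,\theta)$. For each ray from $x_j$ to $I$ which reaches depth $R$, choose a point of $\Gamma Y_R$ within distance $1$ of the first place where it does so. Let $Q$ be the set of chosen points. Define $I'$ and $Q'$ in the same way from $\eta'$.

As $\Sigma$ is connected, the $1$-Lipschitz function $d_{x_j}(\eta,\cdot)$ maps $I$ onto $[0,\theta]$. The shadows $\cO_{x_j}(q,1)$, $q\in Q$, cover $I$ up to a null set. So their diameters add up to at least $\theta$. The same holds for $Q'$. By \eqref{eq:shadow} and the triangle inequality,
\begin{equation}\label{eq:pairs}
	\sum_{(q,q')\in Q\times Q'}e^{-d(q,q')}
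	\ge\sum_{q\in Q}e^{-d(x_j,q)}\sum_{q'\in Q'}e^{-d(x_j,q')}
	\ge\theta^2e^{-2-2\Delta}.
\end{equation}

Let $q$ and $q'$ come from $\xi\in I$ and $\xi'\in I'$. Then $(\xi|\xi')_{x_j}\le\log(1/\theta)$, while $(\xi|q)_{x_j}$ and $(\xi'|q')_{x_j}$ are at least $\rho(x_j)-R-2$. For large $j$, \eqref{eq:hyp} and \eqref{eq:dist} give $d(x_j,[q,q'])\le D$. By thinness of triangles, $[q,q']$ has depth at least $R-1-\Delta$. So if we write $q=\alpha y$ and $q'=\alpha\gamma y'$ with $y,y'\in Y_R$, then $\gamma\in A^j(y,y')$. Given $(y,y',\gamma)$, the point $\alpha^{-1}x_j$ lies within $D$ of $[y,\gamma y']$. By \eqref{eq:pack}, there are at most $N(D+1)(1+|\gamma|)$ possibilities for $\alpha$. The claim now follows from \eqref{eq:pairs}.
\end{proof}

\begin{claim}\label{cla:thin}
If $A(y,y')$ is elementary, then $A^j(y,y')$ is empty for all large $j$.
\end{claim}

\begin{proof}
This is clear if $A(y,y')$ is finite. Otherwise apply Lemma \ref{lem:elem} to this set, and to its inverse with $y$ and $y'$ exchanged. We obtain at most four rays, each ending at a fixed point of a nontrivial element of $\Gamma$. Each half of each segment $[y,\gamma y']$ lies within a fixed distance of a translate of one of them.

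If the claim fails, there are one such ray $\sigma$, fixed at infinity by some $\gamma_0\ne\mathrm{id}$, and a constant $D'$ such that for infinitely many $j$ a point $x'_j\in\Gamma x_j$ is within $D'$ of a point $\sigma(u_j)$. Then $\rho$ is unbounded on $\sigma$, and $u_j\to\infty$. So $\gamma_0$ is not loxodromic. It is therefore parabolic, and $d(\sigma(u),\gamma_0\sigma(u))\to0$ as $u\to\infty$. Hence the number of powers of $\gamma_0$ which move $x'_j$ by at most $2D'+1$ is unbounded. This contradicts \eqref{eq:pack}.
\end{proof}

By Claims \ref{cla:pairs} and \ref{cla:thin} and dominated convergence, the series $\sum(1+|\gamma|)e^{-|\gamma|}$ diverges over some nonelementary set $A(y,y')$. For every $s\in(0,1)$, Proposition \ref{pro:horse} gives an $sd$-large family of depth at least $R-1-3\Delta$. As $R$ is arbitrarily large, $sd$ is abundant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
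If $\Gamma$ is finitely generated and $M$ is geometrically infinite, the last paragraph above shows that $\sum_{\gamma\in\Gamma}(1+|\gamma|)e^{-|\gamma|}=\infty$. Hence $\delta_\Gamma\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
Let $W=B(o,R)$ and let $Y$ be a finite $1$-dense subset of $\partial W$. For $\gamma\in\Gamma_W$ with $d(o,\gamma o)>2R$, there is a segment from $\partial W$ to $\gamma\partial W$ of depth at least $R$. So $\gamma\in A_{R-1}(y,y')$ for some $y,y'\in Y$. One of these finitely many sets has critical exponent at least $\delta_\infty$. By hypothesis, it is not elementary. By Proposition \ref{pro:horse}, $sd$ is abundant for every $s\in(0,\delta_\infty)$. Proposition \ref{pro:concat} gives the first assertion.

In real hyperbolic space, the stabilizer of a boundary point has critical exponent at most $(n-1)/2$. This settles the second assertion if $\delta_\infty=n-1$. If instead $\delta_\infty<\delta_\Gamma=n-1$, then the Poincar\'e series of $\Gamma$ diverges at $\delta_\Gamma$ \cite{ST21,CDST}. Divergence at $n-1$ implies that the conical limit set has full Lebesgue measure \cite{Sul81}. So $\Lambda=\partial X$ and $\Lnc=E$, and Theorem \ref{the:1} applies.
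\end{proof}

\subsection{Final comments}
The bound $\kappa\le-1$ in Theorem \ref{the:1} cannot be relaxed to $\kappa<0$. Indeed, consider the cylinder with metric $dt^2+f(t)^2d\varphi^2$, where $f(t)=\sqrt{1+t^2}-t$. It is negatively curved, and $U=\{t>0\}$ has infinite area. Yet by Clairaut's relation only meridians escape through $U$. The bounds on the derivatives of the curvature were used only to construct the weight $\wu$ and to prove Lemma \ref{lem:volume}. We do not know whether Theorem \ref{the:1} (i) holds without them. Finally, Fuchsian groups of the first kind and infinite coarea show that the constant $1$ in Theorem \ref{the:2} is optimal for connected limit sets. We do not know the optimal constant for finitely generated groups.

\end{document}
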